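\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{\mathbb{R}}
\def\pr{\partial}
\def\K{\mathcal{K}}
\def\Q{\mathcal{Q}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Wild initial data in $H^{5/2}\cap C^1$\\ for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compactly supported velocity field in $H^{5/2}(\R^3)\cap C^1(\R^3)$ from which the $3D$ Euler equations have infinitely many bounded admissible weak solutions. They separate immediately, and may either conserve or dissipate energy. The datum can be placed in any critical Besov space $B^{1+3/p}_{p,q}$ with $q>1$, so uniqueness ends exactly where the classical local theory does. The mechanism is a hyperbolic flow, created by vorticity spread over many scales, which stretches thin swirling rings until their shear violates the Osgood condition.
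\end{abstract}

\section{Introduction and the Main Statement}

We study the Cauchy problem for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:Euler}
\pr_t u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad u(0,\cdot)=u_0 .
\end{equation}
A \emph{weak solution} on $(0,T)$ is a divergence-free field $u\in L^\infty(0,T;L^2)$ such that
\[
\int_0^T\!\!\int \big(u\cdot\pr_t\varphi+u\otimes u:\nabla\varphi\big)\,dx\,dt+\int u_0\cdot\varphi(0,\cdot)\,dx=0
\]
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\R^3)$. It is \emph{admissible} if $\|u(t)\|_2\le\|u_0\|_2$ for almost every $t$. Suppose that $u_0$ has finite energy and lies in $H^s$ with $s>5/2$, in $C^{1,\alpha}$ with $\alpha>0$, or in $B^{1+3/p}_{p,1}$. Then a Lipschitz solution exists for some time \cite{BCD}, and during that time every admissible solution agrees with it \cite{Lions,BDS}. Data with infinitely many admissible solutions are called \emph{wild}. Their existence was discovered by De Lellis and Sz\'ekelyhidi \cite{DLS10}.

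At the endpoints $s=5/2$ and $\alpha=0$ the regularity of the datum need not persist, as shown by Bourgain and Li \cite{BL1,BL2} and by Elgindi and Masmoudi \cite{EM}. This leaves open whether such a datum still determines the flow. In the plane it does: for $u_0\in C^1_c(\R^2)$, Yudovich's energy argument gives uniqueness among all bounded admissible solutions. Our main result is that in space it does not.

\begin{theorem}\label{thm:main}
Let $q>1$ and $\epsilon>0$. There is a divergence-free field $u_0$, supported in $B_\epsilon$ and smooth away from the origin, with
\[
u_0\in C^1\cap H^{5/2}\cap B^4_{1,q},\qquad \|u_0\|_{C^1}+\|u_0\|_{H^{5/2}}+\|u_0\|_{B^4_{1,q}}<\epsilon ,
\]
and there is a nondecreasing function $d:(0,1)\to(0,\infty)$, such that the following holds. For every smooth function $e$ on $(0,1)$ with
\[
\|u_0\|_2^2-d(t)\le e(t)\le\|u_0\|_2^2 ,
\]
the problem \eqref{eq:Euler} has uncountably many bounded weak solutions on $(0,1)$ with $\|u(t)\|_2^2=e(t)$ for almost every $t$. No two of them agree on any interval $(0,\tau)$.
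\end{theorem}

Since $B^4_{1,q}\subset B^{1+3/p}_{p,q}$ for every $p\ge1$, the theorem covers all critical Besov spaces except those with $q=1$, where it is false. Taking $e$ constant gives solutions which conserve energy. Taking $e$ strictly decreasing gives solutions which lose energy from the first instant.

We obtain Theorem \ref{thm:main} from a statement about smooth flows driven by a Reynolds stress. It says that a stress can extract more energy from the flow than it costs, starting from nothing.

\begin{theorem}\label{thm:sub}
Let $q>1$. There are $T>0$, a divergence-free $u_0\in C^1_c\cap B^4_{1,q}$ which is smooth away from the origin, and a smooth solution $(v,p,R)$ of
\begin{equation}\label{eq:ER}
\pr_t v+\dv(v\otimes v+R)+\nabla p=0,\qquad \dv v=0\qquad\text{on }(0,T]\times\R^3
\end{equation}
with the following properties. The field $v\in C^\infty((0,T];L^2)$ is bounded, and $v(t)\rightharpoonup u_0$ in $L^2$ as $t\to0$. The matrix $R$ is symmetric, bounded, and supported in a fixed ball. For all $t\in(0,T]$,
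\begin{equation}\label{eq:budget}
D(t):=\|u_0\|_2^2-\|v(t)\|_2^2>0\qquad\text{and}\qquad \|R(t)\|_1\le \tfrac1{10}D(t).
\end{equation}
\end{theorem}

To our knowledge, no wild datum with bounded vorticity was known. The earlier examples include vortex sheets \cite{Sz}, data of class $C^\beta$ with $\beta<1/3$ \cite{DRS}, and the planar vortices of Mengual \cite{Me}, whose vorticity lies in $L^p$ for a given $p<\infty$. Very recently Choi \cite{Ch}, Hou, Qin, Song and Zhang \cite{HQSZ}, and Coiculescu \cite{Co} proved non-uniqueness for the unforced planar equation with vorticity in $L^p$. Their solutions are much more regular than ours, but their initial vorticity is necessarily unbounded.

The obstacle for more regular data is visible in the energy balance of \eqref{eq:ER}, which under \eqref{eq:budget} gives $D'\le\|\nabla v\|_\infty D$. A structure of size $\ell$ can supply an amount of energy which is only a power of $\ell$. If the velocity gradient at scale $\ell$ is $O(\log(1/\ell))$, as it is for bounded vorticity, one therefore expects $D'\lesssim D\log(1/D)$, and then $D$ cannot leave zero. So the flow has to create a super-logarithmic shear by itself, in arbitrarily short time.

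For this we use the idea of Elgindi and Jeong \cite{EJ}. They observed that odd vorticity which occupies many scales, while remaining small in the critical norm, drives a strong hyperbolic flow for a short time, and that this flow steepens whatever is placed at a smaller scale. Their tool was the Key Lemma of Kiselev and \v{S}ver\'ak \cite{KS}. Data made of separated ``bubbles'' go back to \cite{BL1}, and the axisymmetric form of the argument is due to Jeong and Kim \cite{JK}. In our construction the steepened quantity is the swirl. Three points require something new.

First, the gradient of our datum is continuous, so the large strain must be absent at $t=0$. Our bubbles induce no strain at the origin until they are deformed, and a fixed smooth background flow starts the deformation.

Second, the outer vorticity stops producing strain once it has been squeezed. In \cite{EJ} this is harmless, since squeezing already makes the norm grow. We need instead an unconditional stretching by a large power of $\log(1/\ell)$. We shape the bubbles so that they remain effective over a long range of deformations. A related choice of shape appears in the work of Bang and Cheskidov \cite{BC}.

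Third, strong shear is unstable. We put it in thin rings, where the swirl of an axisymmetric flow is almost passive, like the third component of the $2\frac12$-dimensional flows in \cite{EM,JY} or the swirl in \cite{Luo}. The stress removes each ring before it ceases to be passive, and the energy released pays for the removal of the next, much larger ring. The picture of a disturbance which climbs through infinitely many scales in finite time is due to Lorenz \cite{Lo}.

The solutions in Theorem \ref{thm:main} come from convex integration. We claim neither H\"older regularity nor the local energy inequality for them. The recent blow-up theorems for smooth data \cite{OA,ABC} play no role here. For further results on loss of regularity in three dimensions, see \cite{JMO,BC} and the references there.

\begin{nota}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $[\,\cdot\,]$ for the $C^{1/2}$ seminorm, and $|R|$ for the Frobenius norm. Points are $x=(x_1,x_2,z)$, with $r=(x_1^2+x_2^2)^{1/2}$ and $Jx=(-x_2,x_1,0)$. We set
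\[
A=\mathrm{diag}\big(-\tfrac12,-\tfrac12,1\big),\qquad \K(x)=\frac{3}{4\pi}\frac{r^2z}{|x|^5},\qquad \Q=\{1\le r\le2,\ |z|\le2\}.
\]
The constants $C,c>0$ may change between occurrences. In Section \ref{sec:sub} they may depend on $q$, but never on the indices $j,k,n,j_0$.
\end{nota}

\section{Proof of Theorem \ref{thm:main}}

We use the subsolution criterion of De Lellis and Sz\'ekelyhidi \cite{DLS10}, in the form given in \cite[Section 2]{DLS12}.

\begin{lemma}\label{lem:DLS}
Let $(v,p,R)$ be a smooth solution of \eqref{eq:ER} on $(0,1)\times\R^3$ with $R$ positive definite everywhere, and let $v(t)\rightharpoonup u_0$ in $L^2_{loc}$ as $t\to0$. Then \eqref{eq:Euler} has a distributional solution $u$ with datum $u_0$ and $|u|^2=|v|^2+\tr R$ almost everywhere.
\end{lemma}

In the notation of \cite{DLS12}, the energy density is $\bar e=\frac12(|v|^2+\tr R)$, and the strict subsolution is $(v,\ v\otimes v+R-\frac23\bar eI,\ p+\frac23\bar e)$.

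\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $q\le2$, so that $B^4_{1,q}\subset H^{5/2}$. Both \eqref{eq:ER} and \eqref{eq:budget} are invariant under
\[
(v,R)\mapsto\big(\theta\ell\, v(\theta t,x/\ell),\ \theta^2\ell^2R(\theta t,x/\ell)\big).
\]
Taking $\ell$ small and then $\theta$ small, we may suppose that the datum in Theorem \ref{thm:sub} has the required support and size, and that $T\ge1$. Put $d(t)=\frac14\min_{[t,1]}D$.

The function $\mu=(|R|^2+10^{-4}D^2e^{-2|x|^2})^{1/2}$ is smooth, and $R+\mu I$ is positive definite. By \eqref{eq:budget},
\[
\int\tr(R+\mu I)\,dx\le5\|R\|_1+\tfrac{3}{100}\pi^{3/2}D<\tfrac34D\le e-\|v\|_2^2 .
\]
Hence there is a smooth bounded $\nu(t)>0$ such that, for every $x_0\in\R^3$, the matrix
\[
R_{x_0}=R+\big(\mu+\nu(t)e^{-|x-x_0|^2}\big)I
\]
satisfies $\|v\|_2^2+\int\tr R_{x_0}=e$. The added multiple of $I$ only changes the pressure in \eqref{eq:ER}. Lemma \ref{lem:DLS} gives a bounded weak solution with $|u|^2=|v|^2+\tr R_{x_0}$, so its energy is $e(t)$. Different points $x_0$ give different functions $|u(t,\cdot)|^2$ for almost every $t$.
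\end{proof}

\section{Proof of Theorem \ref{thm:sub}}\label{sec:sub}

All our fields are invariant under rotations about the $z$-axis and under the reflection $z\mapsto-z$. Such a velocity has the form
\[
v=b+\Gamma r^{-2}Jx,\qquad b=b_re_r+b_ze_z,\qquad \curl b=\xi\,Jx ,
\]
with $\Gamma$ even and $\xi$ odd in $z$. We call $b$ the velocity induced by $\xi$; it is given by the Biot--Savart law. We look for a stress
\[
R=\Theta\,Jx\otimes Jx+r^{-2}(Y\otimes Jx+Jx\otimes Y),
\]
where the scalar $\Theta$ and the vector $Y=Y_re_r+Y_ze_z$ have compact support away from the axis. Since $\dv R=-\Theta\,re_r+r^{-2}(\dv Y)Jx$, the system \eqref{eq:ER} is equivalent to
\begin{equation}\label{eq:axi}
(\pr_t+b\cdot\nabla)\Gamma=-\dv Y,\qquad(\pr_t+b\cdot\nabla)\xi=\pr_z\big(\Gamma^2r^{-4}+\Theta\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
|R|\le r^2|\Theta|+\frac{2|Y|}{r},\qquad \frac{d}{dt}\|v\|_2^2=2\int\big(\Theta\,rb_r-r^{-2}\Gamma\dv Y\big)dx .
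\end{equation}

Because our scales are well separated, the following elementary version of the Key Lemma (compare \cite{KS,JK}) is enough.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\xi$ be bounded, compactly supported, axisymmetric and odd in $z$, with $r|\xi|\le m$. Let $b$ be the induced velocity.
\begin{enumerate}
\item[(i)] If $\xi=0$ in $B_{2\ell}$, then $\big|\nabla b(x)-\big(\int\xi\K\big)A\big|\le Cm|x|/\ell$ for $|x|\le\ell$.
\item[(ii)] If $\supp\xi\subset B_\ell$, then $|\nabla b(x)|\le Cm(\ell/|x|)^3$ for $|x|\ge2\ell$, while for $|x|\le2\ell$,
\[
|b_r|\le Cm\,r\log\frac{4\ell}{r},\qquad|b_z|\le Cm|z|\log\frac{4\ell}{|z|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the matrix $\nabla b(0)$ is symmetric, is trace-free, and commutes with the rotations, so it is a multiple of $A$. On the axis,
\[
b_z(ze_z)=\frac1{4\pi}\int\frac{\xi(y)(y_1^2+y_2^2)}{|y-ze_z|^3}\,dy ,
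\]
and differentiating at $z=0$ identifies the multiple. On $B_\ell$ we have $|\nabla^2b|\le Cm\int_{|y|>2\ell}|y|^{-4}dy\le Cm/\ell$. The first bound in (ii) follows from the size of the kernel. The others follow from the log-Lipschitz estimate $|b(x)-b(y)|\le Cm|x-y|\log(8\ell/|x-y|)$ on $B_{2\ell}$, because $b_re_r$ vanishes on the axis and $b_z$ vanishes on the plane $z=0$.
\end{proof}

The next lemma provides the shape of the bubbles. The function $g(S)$ is the strain which a bubble induces at the origin after it has been deformed by $e^{SA}$. It is essential that $c_1$ and $C_1$ do not depend on $L$.

\begin{lemma}\label{lem:shape}
There are absolute constants $c_1,C_1>0$ such that for each integer $L\ge1$ there is a smooth, symmetric, divergence-free field $U$ without swirl, supported in $\Q$, with the following property. If $\curl U=\Xi\,Jx$ and $g(S)=\int\Xi(x)\K(e^{SA}x)\,dx$, then
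\[
g(0)=0,\qquad0\le g\le C_1\ \text{ on }[0,\infty),\qquad g(S)\ge c_1\min(S,1)\ \text{ on }[0,L].
\]
\end{lemma}

\begin{proof}
Fix a nonzero $\phi\in C_c^\infty(1,2)$ with $\phi\ge0$. Fix a nonzero smooth odd function $f_0$ supported in $1\le|z|\le2$, with $f_0\ge0$ on $(1,\frac32)$, $f_0\le0$ on $(\frac32,2)$, and $\int_0^\infty zf_0\,dz=0$. Put
\[
f(z)=\sum_{m=0}^Le^{m/2}f_0(e^{3m/2}z).
\]
By the moment condition there is a smooth odd $H$, supported in $[-2,2]$, with $H''=-f$. Let $U=\curl(\phi(r)H(z)Jx)$. Then $\Xi=-\Delta_5(\phi H)$, where $\Delta_5=\pr_r^2+\frac3r\pr_r+\pr_z^2$, and
\[
g(S)=\frac32\iint\Xi\,k_S\,r^3dr\,dz,\qquad k_S=z\,(e^{-S}r^2+e^{2S}z^2)^{-5/2}.
\]
We have $\Delta_5k_0=0$, and rescaling gives $\Delta_5k_S=(1-e^{-3S})\pr_z^2k_S$. Integrating by parts and changing variables in each term of $f$, we find
\[
g(S)=\frac32(1-e^{-3S})\iint\phi f\,k_S\,r^3dr\,dz=(1-e^{-3S})\sum_{m=0}^LG(S-m),
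\]
where
\[
G(S)=3e^{5S/2}\int_1^2\!\!\int_1^2\frac{\phi(r)\,zf_0(z)}{(r^2+e^{3S}z^2)^{5/2}}\,r^3dz\,dr .
\]
The function $zf_0$ has mean zero on $(1,2)$ and changes sign once, from positive to negative, while the weight is strictly decreasing in $z$. Hence $G>0$. Also $G$ is continuous and $G(S)\le Ce^{-|S|}$. Since $G$ does not depend on $L$, the lemma follows.
\end{proof}

We now define the datum. Choose an integer $B\ge8$ such that $\delta=2/B$ satisfies $q(1-\delta)>1$. Put $P=6B+15$, and fix $L$ so large that
\begin{equation}\label{eq:L}
c_1(L-4)\,\delta\ge7PC_1 .
\end{equation}
Let $U$ be given by Lemma \ref{lem:shape}. The last parameter is an integer $j_0$, which is tacitly taken large in terms of all the preceding choices. Set
\[
\rho_j=e^{-j^2},\qquad\kappa_j=j^{\delta-1},\qquad N_1=2j_0,\qquad N_{k+1}=N_k^B .
\]
The datum is $u_0=u^0+\sum_{j\ge j_0}u^j$, and its pieces are of three kinds.

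The \emph{background} is $u^0=\curl(\frac12\chi(|x|)z\,Jx)$, where $\chi$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. It equals $Ax$ in $B_1$.

If $j\ge j_0$ is not one of the $N_k$, then $u^j=\kappa_j\rho_jU(x/\rho_j)$ is a \emph{bubble}.

If $j=N=N_k$, then $u^N$ is a \emph{ring}. Whenever one ring is under discussion we abbreviate
\begin{equation}\label{eq:param}
\rho=\rho_N,\quad\eta=N^{-4B-11},\quad h=\eta\rho,\quad\lambda=\eta/N,\quad\Lambda=\lambda N^P=N^{2B+3},
\end{equation}
and we note that $\Lambda^2\eta=N^{-5}$. Fix a nonzero $\psi\in C_c^\infty((-1,1)^2)$, even in its second variable, and put
\[
Y^k_0=\frac{\lambda\rho^2h^2}{r}\,\psi\Big(\frac{r-\frac32\rho}{h},\frac zh\Big)e_r,\qquad\Gamma^k_0=\dv Y^k_0,\qquad u^N=\Gamma^k_0\,r^{-2}Jx .
\]
This is a pure swirl, supported in the solid torus $\mathcal T_k=\{|r-\frac32\rho|\le h,\ |z|\le h\}$. Its initial shear is of size $\lambda$. The flow will raise it to $\Lambda$.

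The pieces with $j\ge j_0$ are supported in the disjoint sets $\rho_j\Q$, and $\|\nabla u^j\|_\infty\to0$. Hence $u_0\in C^1_c$, and $u_0$ is smooth away from the origin. Let $(w_j,\ell_j)=(\kappa_j,\rho_j)$ for a bubble, and $(w_j,\ell_j)=(\lambda/\eta,h)=(1/N,h)$ for a ring. In both cases $\|\nabla^3u^j\|_1\le Cw_j\ell_j$ and $\|\nabla^5u^j\|_1\le Cw_j/\ell_j$. So the Littlewood--Paley blocks satisfy
\[
2^{4m}\|\Delta_m(u_0-u^0)\|_1\le C\sum_jw_j\min\big(2^m\ell_j,(2^m\ell_j)^{-1}\big),\qquad m\ge0 .
\]
Since $\ell_{j+1}\le\ell_j/2$ and $\sum w_j^q<\infty$, we obtain $u_0\in B^4_{1,q}$.

It may help to describe the time scale in advance. At time $t$, a bubble adds at most about $\kappa_jt$ to the logarithmic deformation of the next one. So many bubbles lie in the effective range $1\le S\le L$, and together they induce a strain of order $L/t$. Integrating this between two negative powers of $N$ stretches the ring of index $N$ by a power of $N$ proportional to $L$.

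\begin{proof}[Proof of Theorem \ref{thm:sub}]
We first keep only the pieces with $j\le N_n$, and let $n\to\infty$ at the end.

For $N=N_k$, choose smooth nonincreasing functions $\alpha_k,\gamma_k:\R\to[0,1]$ as follows. We take $\gamma_k=1$ on $(-\infty,1/N]$, $\gamma_k=0$ on $[2/N,\infty)$, and $|\gamma_k'|\le2N$. We take $\alpha_k=1$ on $(-\infty,0]$, $\alpha_k=0$ on $[1/N,\infty)$, and
\begin{equation}\label{eq:alpha}
-\alpha_k'\le\frac\Lambda N\Big(1-\alpha_k+e^{-6N^{2B}}\Big).
\end{equation}
Such a function exists. Indeed, the solution of \eqref{eq:alpha} with equality falls from $1$ to $0$ in a time less than $7N^{-2}$. Extend it by constants, translate it and mollify it; the linear inequality \eqref{eq:alpha} is preserved.

Let $\xi^j$ and $\Gamma^k$ start from $\curl u^j=\xi^j(0)Jx$ for the background and the bubbles, and from $\xi^{N_k}(0)=0$, $\Gamma^k(0)=\Gamma_0^k$ for the rings. We set
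\[
\xi=\sum_jc_j(t)\xi^j,\qquad\Gamma=\sum_ka_k(t)\Gamma^k,
\]
let $b$ be the velocity induced by $\xi$, and solve
\begin{equation}\label{eq:system}
(\pr_t+b\cdot\nabla)\Gamma^k=0,\qquad(\pr_t+b\cdot\nabla)\xi^j=
\begin{cases}a_k^2\,\pr_z\big((\Gamma^k)^2r^{-4}\big)&\text{if }j=N_k,\\0&\text{otherwise.}\end{cases}
\end{equation}
The factors $a_k$ and $c_j$ are defined through
\[
g_j=c_j\int\xi^j\K\,dx,\qquad\sigma_j=\sum_{i<j}g_i,\qquad S_j(t)=\int_0^t\sigma_j\,dt' .
\]
Let $t_k$ be the first time at which $S_{N_k}=P\log N_k$, with $t_k=\infty$ if there is none. Then
\[
a_k(t)=\alpha_k(t-t_k),\qquad c_j(t)=\gamma_k(t-t_k)\ \text{ for }N_k<j\le N_{k+1},
\]
and $c_j=1$ for $j\le N_1$. These factors depend only on the past. The system is locally solvable in every $H^m$ by the usual energy method, since the $\Gamma^k$ are supported away from the axis. We denote by $\Phi$ the flow of $b$, and we discard $\Gamma^k$ after the time $t_k+1/N_k$. Initially $g_0=1$ and all other $g_j$ vanish.

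\medskip
\textbf{Claim.} There is an absolute constant $T\le1/2$ such that, for every $n$, the solution exists on $[0,T]$ and has the following properties.
\begin{enumerate}
\item[(a)] $\supp\xi^0\subset\{\frac12\le|x|\le3\}$, and $0\le\sigma_j\le\sqrt j$ for $j\ge j_0$.
\item[(b)] For $j\ge j_0$, write the position of a particle starting at $\rho_j(r_0,z_0)\in\rho_j\Q$, $z_0\ne0$, as
\[
r=\rho_jr_0\,e^{-S_j/2+E_1},\qquad z=\rho_jz_0\,e^{S_j+E_2}.
\]
Then $|E_1|\le1$ and $|E_2|\le\frac12(1+|\log|z_0||)$.
\item[(c)] For $N=N_k$ and $t\le t_k+1/N$, the matrix $M=e^{-S_NA}\nabla\Phi$ satisfies $|M-I|\le\frac14$ on $\mathcal T_k$, and $[\xi^N]\le e^{N^3}$.
\end{enumerate}
We argue by continuity: we assume (a)--(c) on a subinterval $[0,t]$ and improve them in Steps 1--3.

\medskip
\textbf{Step 1. Separation of the pieces.} Consider a ring for $t\le t_k+1/N$, and write $S=S_N$. By (a), $S$ is nondecreasing and $S\le P\log N+1$. By (b), $r$ is comparable to $\rho e^{-S/2}$ on $\Phi(t,\mathcal T_k)$. Since $(\nabla\Gamma^k)\circ\Phi=e^{-SA}M^{-T}\nabla\Gamma_0^k$, property (c) gives
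\begin{equation}\label{eq:Gamma}
|\Gamma^k|\le C\lambda\rho h,\qquad|\nabla\Gamma^k|\le C\lambda\rho\,e^{S/2},\qquad|\pr_z\Gamma^k|\le C\lambda\rho\,e^{-S}.
\end{equation}
Integrating \eqref{eq:system} along trajectories, we get $|\xi^N|\le C\lambda^2\eta\,e^S/\rho$. Therefore
\begin{equation}\label{eq:xiring}
r|\xi^N|\le C\lambda^2\eta N^{P/2},\qquad\rho|\xi^N|\le CN^{-5}\le\kappa_N^2 .
\end{equation}
The second bound persists after $t_k+1/N$, when $\xi^N$ is only transported.

By (a) and (b), every piece with $j\ge j_0$ now satisfies $r|\xi^j|\le C\kappa_j$. It is supported in the ball of radius $12\rho_je^{S_j}$, and in the shell $e^{-2\sqrt j}\le|x|/\rho_j\le e^{2\sqrt j}$. Let $b^j$ be the velocity induced by $c_j\xi^j$, let $\hat b^j=b-b^j$, and let
\[
\A_j=\{e^{-3\sqrt j}\le|x|/\rho_j\le e^{3\sqrt j}\}.
\]
Recall that $\rho_{j+1}/\rho_j=e^{-2j-1}$. Applying Lemma \ref{lem:key}(i) to the outer pieces and Lemma \ref{lem:key}(ii) to the inner ones, we find
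\begin{equation}\label{eq:ext}
|\nabla\hat b^j-\sigma_jA|\le e^{-j},\qquad|\nabla^m\hat b^j|\le e^{C_mj^2}\qquad\text{on }\A_j .
\end{equation}
The second bound holds because $\hat b^j$ is harmonic near $\A_j$. Integrate the first bound along a meridian of the sphere through $x$, up to the axis or to the plane $z=0$. This gives
\begin{equation}\label{eq:ext2}
\Big|\frac{\hat b^j_r}{r}+\frac{\sigma_j}2\Big|+\Big|\frac{\hat b^j_z}{z}-\sigma_j\Big|\le Ce^{-j}\qquad\text{on }\A_j .
\end{equation}

\medskip
\textbf{Step 2. The hyperbolic flow.} The velocity $b$ is bounded by an absolute constant. So for a small absolute $T$, the support of $\xi^0$ stays well inside the shell in (a). Also $g_0'=\int\xi^0\,b\cdot\nabla\K$ is bounded, so we may assume $\frac34\le g_0\le\frac54$.

For a particle as in (b) we have $E_1'=b_r/r+\sigma_j/2$ and $E_2'=b_z/z-\sigma_j$. Use \eqref{eq:ext2} for $\hat b^j$, and Lemma \ref{lem:key}(ii) with $\ell=12\rho_je^{S_j}$ for $b^j$. We obtain
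\begin{equation}\label{eq:E}
|E_1|\le C\kappa_j(1+S_j),\qquad|E_2|\le C\kappa_j(1+|\log|z_0||).
\end{equation}
As $\kappa_j(1+S_j)\le2j^{-1/4}$, this improves (b).

The errors $E_1,E_2$ change the value of $\K$ along a trajectory by a factor between $e^{-8E}$ and $e^{8E}$, where $E=\max(|E_1|,|E_2|)$. Write $S=S_j$ and substitute $y=e^{3S/2}|z_0|$. By \eqref{eq:E},
\[
\int_\Q|\K(e^{SA}x)|\,(e^{8E}-1)\,dx\le C\kappa_je^{-S/2}\int_0^\infty\frac{y\,(1+S+|\log y|)}{(1+y^2)^{5/2}}\,(y^{1/2}+y^{-1/2})\,dy\le C\kappa_j .
\]
The same substitution gives $\int_\Q|\K(e^{SA}x)|\,dx\le C$. Put $\hat\kappa_j=\kappa_j$ for a bubble and $\hat\kappa_j=0$ for a ring. Since $\Phi$ preserves volume, these two bounds and \eqref{eq:xiring} show that
\begin{equation}\label{eq:g}
|g_j-c_j\hat\kappa_j\,g(S_j)|\le C\kappa_j^2\qquad(j\ge j_0).
\end{equation}
The sum of the right-hand sides over $j\ge j_0$ is at most $\frac14$. Hence
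\begin{equation}\label{eq:sigma}
\frac12+\sum_{j_0\le i<j}c_i\hat\kappa_i\,g(S_i)\le\sigma_j\le Cj^\delta ,
\end{equation}
which improves (a), because $g\ge0$ and $\delta\le\frac14$.

\medskip
\textbf{Step 3. The swirl is passive.} Return to a ring, for $t\le t_k+1/N$. We use two standard estimates for the velocity induced by a vorticity $\omega$ supported in the unit ball, with $|\omega|\le m$ (see \cite{MB}). Its gradient is bounded by $Cm\log(e+[\omega]/m)$, and the $C^{1/2}$ seminorm of its gradient is bounded by $C[\omega]$. From the first of these, together with \eqref{eq:xiring}, (c) and \eqref{eq:ext}, we get
\[
|\nabla b-\sigma_NA|\le\varepsilon:=CN^3\lambda^2\eta N^{P/2}+e^{-N}\qquad\text{on }\A_N .
\]
By \eqref{eq:param}, $\varepsilon N^{3P/2}\le CN^{-2}$. Now
\[
\pr_tM=e^{-SA}\big(\nabla b\circ\Phi-\sigma_NA\big)e^{SA}\,M .
\]
The matrix multiplying $M$ is of size at most $C\varepsilon e^{3S/2}\le CN^{-2}$, and its third row is of size at most $C\varepsilon$. Therefore $|M-I|\le CN^{-2}$, and the third row of $M-I$ is $O(\varepsilon)$. The latter fact gives
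\begin{equation}\label{eq:thin}
|\nabla\Phi\,e_r|=|e^{SA}Me_r|\le Ce^{-S/2}+C\varepsilon e^S\le Ce^{-S/2}\qquad\text{on }\mathcal T_k .
\end{equation}

Next let $X=\lambda\rho^2[\xi^N]$ and $Z=[\nabla\Gamma^k]$. Both seminorms can be computed on the set $\Phi(t,\mathcal T_k)\subset\A_N$. On this set $b$ has Lipschitz constant at most $CN$, and the seminorm of $\nabla b$ is at most $C\rho e^{-S/2}[\xi^N]+e^{CN^2}$. Differentiate the difference quotients along pairs of trajectories, using \eqref{eq:system} and $(\pr_t+b\cdot\nabla)\nabla\Gamma^k=-(\nabla b)^T\nabla\Gamma^k$. With \eqref{eq:Gamma} we obtain, in integrated form,
\[
Z'\le CNZ+CX+e^{CN^2},\qquad X'\le CNX+C\lambda^2\eta\,e^{2S}Z+e^{CN^2}.
\]
Since $\lambda^2\eta e^{2S}\le C\Lambda^2\eta\le1$, Gronwall's inequality gives $[\xi^N]\le e^{CN^2}$. This improves (c).

Finally, fix one piece. Near its support, all derivatives of $\hat b^j$ are bounded independently of $n$. The functions $\xi^j$ and $\nabla\Gamma^k$ are bounded, and $\Gamma^k$ stays away from the axis. After cutting off $\hat b^j$, the Beale--Kato--Majda argument \cite{MB} therefore applies to \eqref{eq:system} for this piece alone. It yields
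\begin{equation}\label{eq:Hm}
\|\xi^j\|_{H^m}\le C_{j,m},\qquad\|\Gamma^k\|_{H^{m+1}}\le C_{k,m},\qquad\text{uniformly in }n .
\end{equation}
So the solution can be continued, and the Claim is proved.

\medskip
\textbf{Step 4. The time scale.} We show that
\begin{equation}\label{eq:tk}
N_k^{-1/2}\le t_k\le N_k^{-\delta/3}.
\end{equation}
The lower bound follows from (a). Note that $N_k^{-\delta/3}=N_{k-1}^{-2/3}$ for $k\ge2$. So, with $N=N_k$, the lower bounds for $t_1,\dots,t_{k-1}$ give $c_j=1$ for all $j\le N$ and $t\le N^{-\delta/3}$. We work on this time interval.

By \eqref{eq:g} and \eqref{eq:sigma}, we have $t/2\le S_j\le S_N+\frac14$ for $j_0\le j\le N$. As long as $S_N\le L-1$, Lemma \ref{lem:shape} then gives $g(S_j)\ge c_1t/2$. The indices in $[N/2,N)$ all belong to bubbles, so $\sigma_N\ge cN^\delta t$ by \eqref{eq:sigma}. Consequently
\[
S_N(t)\ge L-1\qquad\text{for }t\ge t_*:=CN^{-\delta/2}.
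\]

Fix such a $t$, and consider $S_j(t)$ as a function of $j$. It starts from $S_{j_0}\le1$, and by \eqref{eq:g},
\[
S_{j+1}-S_j\le C_1\hat\kappa_jt+C\kappa_j^2\le1 .
\]
Let $j_2\le N$ be the first index with $S_{j_2}\ge L-1$, and let $j_1<j_2$ be the last earlier index with $S_{j_1}\le1$. For $j_1<j<j_2$ we have $1<S_j<L-1$, so $g(S_j)\ge c_1$. The increments at these indices add up to at least $L-3$. Hence $C_1t\sum_{j_1<j<j_2}\hat\kappa_j\ge L-4$, and \eqref{eq:sigma} gives
\[
\sigma_N(t)\ge\frac{c_1(L-4)}{C_1\,t}.
\]
Integrating from $t_*$ to $N^{-\delta/3}$ and using \eqref{eq:L}, we get $S_N(N^{-\delta/3})\ge\frac76P\log N-C>P\log N$. This proves \eqref{eq:tk}.

It follows that the intervals
\[
I_k=[t_k,\,t_k+1/N_k],\qquad I_k'=[t_k+1/N_k,\,t_k+2/N_k]
\]
lie in $(0,T)$ and occur in the order $I_n,I_n',I_{n-1},I_{n-1}',\dots,I_1,I_1'$. During $I_k$ the swirl of the $k$th ring is removed. During $I_k'$ all the remaining smaller pieces are removed.

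\medskip
\textbf{Step 5. The energy balance.} Define $Y^k$ by $Y^k\circ\Phi=\nabla\Phi\,Y_0^k$. Since $\Phi$ preserves volume, $\dv Y^k=\Gamma^k$. Put
\[
Y=-\sum_ka_k'Y^k,\qquad\Theta=\sum_jc_j'\int_{-\infty}^z\xi^j\,dz' .
\]
The function $\Theta$ has compact support because each $\xi^j$ is odd in $z$. The $\Gamma^k$ have disjoint supports, and $c_{N_k}=1$ wherever $a_k\ne0$. So \eqref{eq:system} implies \eqref{eq:axi}, and we have a smooth solution $(v,p,R)$ of \eqref{eq:ER}.

Let $D(t)=\|v(0)\|_2^2-\|v(t)\|_2^2$. Outside the intervals $I_k$ and $I_k'$, we have $R=0$ and $D$ is constant. For $N=N_k$ put
\[
\E_k=\lambda^2\rho h^4N^P,\qquad\text{so that}\qquad N^{-C}\rho_N^5\le\E_k\le1,\qquad\E_{k+1}\ge e^{-6N^{2B}} .
\]

On $I_k$, the factor $e^S$ is comparable to $N^P$. By (b) and \eqref{eq:thin},
\begin{equation}\label{eq:gain}
\int\frac{(\Gamma^k)^2}{r^2}\,dx\ge c\,\E_k,\qquad\int\frac{|Y^k|}{r}\,dx\le C\lambda\rho h^4=C\,\frac{\E_k}{\Lambda}.
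\end{equation}
Thus the energy stored in the ring exceeds the cost of the stress by the factor $\Lambda$. From \eqref{eq:energy} we get $D'\ge-c\,\E_k(a_k^2)'$. Together with \eqref{eq:alpha} and \eqref{eq:gain}, this gives on $I_k$
\begin{equation}\label{eq:Ik}
D(t)\ge D(t_k)+c(1-a_k)\E_k,\qquad\|R(t)\|_1\le\frac CN\big((1-a_k)\E_k+\E_{k+1}\big).
\end{equation}

On $I_k'$, only terms with $j>N$ appear in $\Theta$. The $j$th term is bounded by $CNe^{2\sqrt j}$. It is supported in $\A_j$, within the region $r,|z|\le e^{2\sqrt j}\rho_j$. There $|b_r|/r\le Cj$, by \eqref{eq:ext2} and Lemma \ref{lem:key}(ii). So \eqref{eq:energy} gives on $I_k'$
\begin{equation}\label{eq:Ik'}
\|R(t)\|_1+|D'(t)|\le CN\sum_{j>N}j\rho_j^5e^{12\sqrt j}\le e^{-N}\rho_N^5\le\frac{\E_k}{N}.
\end{equation}

By \eqref{eq:Ik}, \eqref{eq:Ik'} and downward induction on $k$, there is $c_2>0$ such that
\begin{equation}\label{eq:Dlow}
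D(t)\ge c_2\E_k\qquad\text{for }t\ge t_k+1/N_k,\quad1\le k\le n .
\end{equation}
In particular $D(t_k)\ge c_2\E_{k+1}$ for $k<n$, which pays for the last term in \eqref{eq:Ik}. We conclude that
\begin{equation}\label{eq:final}
\|R(t)\|_1\le\tfrac1{10}D(t)\qquad\text{for }t\ge t_n+1/N_n .
\end{equation}
The bounds on $\Gamma^k$, $Y^k$ and $\Theta$ above also show that $v$, $R$ and $\|R(t)\|_1$ are bounded on all of $[0,T]$, uniformly in $n$.

\medskip
\textbf{Step 6. The limit.} Denote the solution just constructed by $(v_n,p_n,R_n)$. By \eqref{eq:tk}, we may pass to a subsequence along which each time $t_k$ converges.

Given $\tau>0$, choose $k$ with $N_k^{-\delta/3}+2/N_k<\tau$. For $n>k$, only the pieces with $j\le N_k$ enter $v_n$ and $R_n$ on $[\tau,T]$. By \eqref{eq:Hm} and the equations, all space and time derivatives of $v_n$ and $R_n$ are bounded in $L^2$ on $[\tau,T]$, uniformly in $n$. Moreover $\curl v_n$ and $R_n$ are supported in $B_3$. Along a further subsequence, $(v_n,R_n)$ therefore converges in $C^m([\tau,T];H^m)$, for all $m$ and $\tau$, to a smooth bounded solution $(v,R)$ of \eqref{eq:ER}.

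We have $v_n(0)\to u_0$ in $L^2$. So \eqref{eq:Dlow} and \eqref{eq:final} pass to the limit and give \eqref{eq:budget}. Finally, $v_n\otimes v_n+R_n$ is bounded in $L^\infty(0,T;L^1)$, so $\pr_tv_n$ is bounded in $L^\infty(0,T;H^{-3})$. Hence $v(t)\rightharpoonup u_0$ as $t\to0$.
\end{proof}

\begin{rem}
The only genuinely three-dimensional effect is the factor $\Lambda=\lambda N^P$ in \eqref{eq:gain}, which comes from the stretching of the vorticity of the ring. At the level of the $k$th ring, the logarithm of the ratio $\E_k/\E_{k+1}$ is about $5N^{2B}$. The shear $\Lambda=N^{2B+3}$ is large enough to cross this ratio within a time $1/N$. This is the failure of the Osgood condition described in the introduction.
\end{rem}

\section{Open Problems}

We close with three questions which the proof leaves open.

\subsection{Problem 1: Regularity of the Solutions}

The mean flow $v$ is smooth for $t>0$, but Lemma \ref{lem:DLS} produces solutions which are only bounded. Can a $C^1$ datum have two admissible solutions which are H\"older continuous, or whose vorticity stays in $L^p$ for some $p>1$? For H\"older continuity, the schemes of \cite{DRS} would require quantitative bounds on $(v,R)$ as $t\to0$.

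\subsection{Problem 2: Local Energy Inequality and Viscosity}

We move the energy released by one ring to the next one instantaneously. The global energy inequality allows this, but the local one may not. We do not know whether Theorem \ref{thm:main} holds for solutions satisfying the local energy inequality. Nor do we know whether the vanishing viscosity limit from our datum is unique.

\subsection{Problem 3: The Size of the Set of Wild Data}

Step 3 relies on exact axial symmetry, which excludes the Kelvin--Helmholtz instability of the rings. For this reason we cannot insert the construction into a general smooth flow. Are wild data dense among the divergence-free fields in $H^{5/2}\cap C^1$?

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
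\bibitem{BC} J. Bang and A. Cheskidov, \emph{Sharp ill-posedness of the Euler equations in Lorentz spaces}, arXiv:2605.16502.
\bibitem{BL1} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).
\bibitem{BL2} J. Bourgain and D. Li, \emph{Strong illposedness of the incompressible Euler equation in integer $C^m$ spaces}, Geom. Funct. Anal. 25 (2015).
\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).
\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.
\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.
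\bibitem{DRS} S. Daneri, E. Runa and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the Euler equations up to Onsager's critical exponent}, Ann. PDE 7 (2021).
\bibitem{DLS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{DLS12} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The $h$-principle and the equations of fluid dynamics}, Bull. Amer. Math. Soc. 49 (2012).
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).
\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.
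\bibitem{JK} I.-J. Jeong and J. Kim, \emph{A simple proof of ill-posedness for incompressible Euler equations in critical Sobolev spaces}, arXiv:2111.14078.
\bibitem{JMO} I.-J. Jeong, L. Mart\'inez-Zoroa and W. S. O\.za\'nski, \emph{Instantaneous continuous loss of Sobolev regularity for the 3D incompressible Euler equation}, arXiv:2508.06333.
\bibitem{JY} I.-J. Jeong and T. Yoneda, \emph{Vortex stretching and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, Math. Ann. 380 (2021).
\bibitem{KS} A. Kiselev and V. \v{S}ver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{Lo} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus 21 (1969).
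\bibitem{Luo} X. Luo, \emph{Sharp norm inflation for 3D Euler and Navier--Stokes equations}, preprint, 2025.
\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
\bibitem{Me} F. Mengual, \emph{Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data}, Comm. Math. Phys. 405 (2024).
\bibitem{OA} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026.
\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011).
\end{thebibliography}

\end{document}
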